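\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quantitative critical norm blow-up]{The optimal quantitative form of critical norm blow-up for the energy supercritical nonlinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $u_t-\Delta u=|u|^{p-1}u$ in $\R^n$ for every $p>(n+2)/(n-2)$. We prove that the critical norm of a blow-up solution drops below $A$ on at most $\exp(A^C)$ dyadic time scales. We also prove that a solution whose critical norm stays below $A$ is bounded by $\exp\exp(A^C)\,t^{-1/(p-1)}$, where the previous bound had four exponentials. For even $n$ and $p<(n+6)/(n-2)$, we show that both remaining exponentials are necessary. For nonnegative solutions, one exponential suffices.
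\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{eq:main}
 u_t-\Delta u=|u|^{p-1}u \ \mbox{ in }\R^n\times(0,T),\qquad u(\cdot,0)=u_0,
\end{equation}
where $n\ge3$ and $p>p_S:=(n+2)/(n-2)$. Put
\[
 \beta:=\frac1{p-1},\qquad q_c:=\frac{n(p-1)}2 .
\]
The scaling $u\mapsto\lambda^{2\beta}u(\lambda x,\lambda^2t)$ preserves the equation and the $L^{q_c}$ norm. Each $u_0\in L^{q_c}(\R^n)$ generates a unique classical solution in $C([0,T);L^{q_c})\cap L^\infty_{\rm loc}((0,T);L^\infty)$, see \cite{BC,QS}. Here $T$ is the maximal existence time.

Brezis and Cazenave \cite{BC} asked whether $\|u(t)\|_{q_c}\to\infty$ when $T<\infty$. Mizoguchi and Souplet \cite{MS} proved this for type I blow-up. Miura and Takahashi \cite{MT} proved it for all solutions with $p>p_S$ by a compactness argument, and raised the problem of making the result quantitative. Barker, Miura and Takahashi \cite{BMT} then adapted the method of Tao \cite{Ta} and Palasek \cite{Pa}. They obtained
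\[
 \limsup_{t\to T}\frac{\|u(t)\|_{q_c}}{(\log\log\log\log\frac1{T-t})^{c}}=\infty
\]
from an a priori estimate with four exponentials. That estimate requires a bound on the norm at all times, so it does not quantify the full limit in \cite{MT}.

Our first result quantifies the full limit and removes two logarithms.

\begin{theorem}\label{th:count}
Let $n\ge3$, $p>p_S$ and $u_0\in L^{q_c}(\R^n)$, and assume that $T<\infty$. Set $I_j:=[T-2^{-j}T,T-2^{-j-1}T)$. There is $C=C(n,p)$ such that, for all $A\ge A_0(u)$,
\[
 \#\Big\{j\ge1;\ \inf_{t\in I_j}\|u(t)\|_{q_c}<A\Big\}\le\exp(A^C).
\]
In particular, there is $c=c(n,p)>0$ such that, for large $J$, we have $\inf_{I_j}\|u(t)\|_{q_c}\ge(\log j)^c$ for all $j\le J$ with at most $\sqrt J$ exceptions.
\end{theorem}

On $I_j$, the number $\log j$ is comparable to $\log\log(1/(T-t))$. The corresponding a priori estimate is as follows.

\begin{theorem}\label{th:apriori}
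Let $n\ge3$, $p>p_S$, $A\ge2$ and $0<t<T$. If $\|u(s)\|_{q_c}\le A$ for $0\le s\le t$, then
\[
 \|u(t)\|_\infty\le\exp\exp(A^C)\,t^{-\beta},\qquad C=C(n,p).
\]
If in addition $u\ge0$, then $\|u(t)\|_\infty\le\exp(A^C)\,t^{-\beta}$.
\end{theorem}

One of the two exponentials comes from Carleman inequalities. It is not a loss of the method.

\begin{theorem}\label{th:sharp}
Let $n\ge4$ be even and $p_S<p<(n+6)/(n-2)$. There is $c=c(n,p)>0$ with the following property. For every large $A$, there are $u_0\in C_0^2(\R^n)$ and $t_*\in(1/2,1)$ with $t_*<T$ such that
\[
 \sup_{0\le s\le t_*}\|u(s)\|_{q_c}\le A,\qquad \|u(t_*)\|_\infty\ge\exp\exp(A^c).
\]
\end{theorem}

For the three dimensional Navier--Stokes equations, the qualitative results are due to Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS} and to Seregin \cite{Se}. Tao \cite{Ta} quantified the former with three exponentials, and Barker and Prange \cite{BP} quantified the latter. See \cite{Ba} for improvements under approximate axisymmetry. We know of no earlier result of this kind in which a double exponential is shown to be necessary.

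As in \cite{Ta,BMT}, we show that many scales leave a trace in $u$ at the final time, and we add up these traces. The proof differs from theirs in two points, and the example needs a third idea.

(i) The Giga--Kohn monotonicity formula is used in \cite{MT} to obtain a self-similar limit. We use it to find many scales on which $u$ is self-similar up to an exponentially small error. On such a scale, $u$ is regular outside a ball of polynomial radius. This avoids the search for an annulus of regularity, which costs one exponential in \cite{BMT}.

(ii) Smallness must then be propagated into the region where $u$ may be very large. The Pohozaev identity shows that a concentration cannot be surrounded by an annulus on which $u$ is small. Hence a concentration reached by unique continuation splits into two at the next scale, and both can again be reached. The critical norm allows only $C\log A$ such generations, so the total loss is polynomial.

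(iii) Theorem \ref{th:sharp} comes from self-similar solutions of size $\ell^C$ with tails of size $e^{-c\ell}$. We obtain them by a linking argument among functions with angular frequency at least $\ell$.

\begin{remark}[Lower dimensional Sobolev exponents]
If $p=(d+2)/(d-2)$ with an integer $3\le d<n$, rescaled solutions can lose compactness along $(n-d)$-dimensional surfaces, see \cite{WW,dP}. This includes $p=3$ for $n\ge5$ and $p=2$ for $n\ge7$. We take no limits of solutions, and Theorems \ref{th:count} and \ref{th:apriori} cover these exponents.
\end{remark}

\begin{remark}[What is not proved]
In the examples quoted in \cite{MT,BMT}, the critical norm grows like a power of $|\log(T-t)|$. For general solutions we obtain only the double logarithm of Theorem \ref{th:count}, and not at every scale. Theorem \ref{th:sharp} shows that the a priori estimate is optimal, in the stated range of $n$ and $p$. It does not show that a single solution grows so slowly. However, the self-similar solutions of Proposition \ref{pro:profile} satisfy
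$\int_{B_1}|u|^{q_c}dx\le\ell^C+e^{-c\ell}|\log(T-t)|$.
Thus no local logarithmic lower bound can hold with a constant depending only on $n$ and $p$.
\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:GK} contains regularity criteria, and Section \ref{sec:Car} contains estimates of unique continuation. Section \ref{sec:key} gives the lower bound for the trace left by one scale. Section \ref{sec:ex} constructs the self-similar solutions, and Section \ref{sec:pr} proves the theorems. Unless stated otherwise, $C$ and $c$ depend only on $n$ and $p$.

\section{Giga--Kohn energy}\label{sec:GK}
Put $m:=2(p+1)/(p-1)=2+4\beta$. The condition $p>p_S$ is equivalent to $m<n$, and also to $p+1<q_c$. A \emph{bounded solution on $[t_-,t_+]$} is a classical solution such that $u$ and $\nabla u$ are bounded on $\R^n\times[t_-,t_+]$. For $a\in\R^n$ and $t_-<b\le t_+$, set
\[
 w(y,\tau)=w_{(a,b)}(y,\tau):=(b-t)^\beta u(x,t),\quad y=\frac{x-a}{\sqrt{b-t}},\quad\tau=-\log(b-t).
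\]
With $\cL:=\Delta-\frac12y\cdot\nabla$ and $\rho:=e^{-|y|^2/4}$, we have
\begin{equation}\label{eq:w}
 w_\tau=\cL w-\beta w+|w|^{p-1}w .
\end{equation}
The Giga--Kohn energy is
\[
 E_{(a,b)}(t)=\cE(\tau):=\int\Big(\frac{|\nabla w|^2}2+\frac{\beta w^2}2-\frac{|w|^{p+1}}{p+1}\Big)\rho\,dy .
\]
By \cite{GK} (see also \cite[Lemmas 2.1, 2.3]{MT}),
\begin{gather}
 \cE'=-\int w_\tau^2\rho,\qquad \frac12\frac d{d\tau}\int w^2\rho=-2\cE+\frac2m\int|w|^{p+1}\rho,\label{eq:GK1}\\
 \cE\ge0,\qquad\int w^2\rho\le C\cE^{2/(p+1)} .\label{eq:GK2}
\end{gather}
Let $J$ be an interval with $1/10\le|J|\le1$, and put $Y:=\int_J\int|w|^{p+1}\rho$. Integrating the second identity in \eqref{eq:GK1}, once against a cutoff in $\tau$ and once without, we get
\begin{equation}\label{eq:GK3}
 \min_J\cE\le C(Y+Y^{2/(p+1)}),\qquad Y+\int_J\int|\nabla w|^2\rho\le C(1+\max_J\cE).
\end{equation}
We say that $u$ has \emph{energy at most $A$ on $[t_-,t_+]$} if it is a bounded solution there and $E_{(a,b)}(t)\le A$ for all $a\in\R^n$ and $t_-\le t<b\le t_+$.

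The first lemma is a variant of \cite[Theorem 4.1]{MT}. The choice of a point in its proof is the usual doubling argument.

\begin{lemma}\label{lem:fw}
For each $\kappa\in(0,1]$ there are $\eps,A_0>0$ such that the following holds. Let $u$ have energy at most $A\ge A_0$ on $[t-4r^2,t]$. If
\[
 r^{m-2-n}\int_{t-4r^2}^{t-3r^2}\int_{B_r(z)}|u|^{p+1}\le\eps\quad\mbox{for all }z\in B_{Ar}(x),
\]
then $|u(x,t)|\le\kappa r^{-2\beta}$.
\end{lemma}

\begin{proof}
We may take $r=1$ and $(x,t)=(0,0)$. Suppose that $|u(0,0)|>\kappa$. Put $d:=1-\max\{|x|,\sqrt{-t}\}$, and let $(a,b)$ maximize $d^{2\beta}|u|$ on $\overline{B_1}\times[-1,0]$. Define $\lambda$ by $|u(a,b)|=\kappa\lambda^{-2\beta}$. Then $\lambda\le d(a,b)$, and $|u|\le2^{2\beta}|u(a,b)|$ on $B_{\lambda/2}(a)\times[b-\lambda^2/4,b]$. By interior estimates, $|u|\ge|u(a,b)|/2$ on $B_{c\lambda}(a)\times[b-c^2\lambda^2,b]$.

Now \eqref{eq:GK2} at the time $b-c^2\lambda^2$ and the monotonicity give $E_{(a,b)}\ge c\kappa^{p+1}$ on $[-4,-3]$. By the first inequality in \eqref{eq:GK3},
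\[
 \int_{-4}^{-3}\int|u|^{p+1}e^{-|x-a|^2/16}\,dxdt\ge c(\kappa)>0 .
\]
By the second one, $\int_{-4}^{-3}\int_{B_1(z)}|u|^{p+1}\le CA$ for every $z$. Hence the left side is at most $C\eps+CAe^{-cA^2}$. This is a contradiction for small $\eps$ and large $A_0$.
\end{proof}

The next lemma lets us use the critical norm at a single time. It is an analog of local-in-space smoothing for the Navier--Stokes equations \cite{JS}.

\begin{lemma}\label{lem:LS}
For each $\kappa\in(0,1]$ there are $\eps,A_0>0$ such that the following holds. Let $u$ have energy at most $A\ge A_0$ on $[t_0,t]$. If $\|u(t_0)\|_{L^{q_c}(B_R(x))}\le\eps$ with $R=A^2\sqrt{t-t_0}$, then $|u(x,t)|\le\kappa(t-t_0)^{-\beta}$.
\end{lemma}

\begin{proof}
We may assume that $t_0=0$ and $p\kappa^{p-1}\le1$. Call $(x',t')$ bad if $|u(x',t')|>\kappa t'^{-\beta}$, and suppose that $(x_1,t_1):=(x,t)$ is bad. As long as possible, choose bad points with
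\[
 t_{j+1}\le t_j/2,\qquad x_{j+1}-x_j\in\sqrt{t_j}\,Q,\qquad Q:=[-3A,3A]^n .
\]
The process stops because $u$ is bounded. All these cubes stay within distance $CA\sqrt t\le R$ of $x$. After rescaling the last point to $(0,1)$, we have
\[
 |u(0,1)|>\kappa,\qquad |u|\le\kappa t^{-\beta}\mbox{ on }Q\times(0,1/2],\qquad\|u(0)\|_{L^{q_c}(Q)}\le\eps .
\]

Let $\bar u$ solve \eqref{eq:main} with data $|u(0)|1_Q$. By the small data theory \cite[Section 20]{QS}, $0\le\bar u\le C\eps t^{-\beta}$. The function $z:=(|u|-\bar u)_+$ satisfies $z_t-\Delta z\le Vz$. Here $V:=p|u|^{p-1}$ is bounded, and $V\le1/t$ on $Q\times(0,1/2]$. Moreover, $z\to0$ uniformly on $[-2A,2A]^n$ as $t\to0$.

Let $d_1,\dots,d_{2n}$ be the distances to the faces of $[-2A,2A]^n$, and set $\Psi:=e^{2(\beta+1)}t^{-\beta}\sum_ie^{-d_i^2/(8t)}$. In the part of this cube where $\min_id_i^2\ge16(\beta+1)t$, we have $\Psi_t-\Delta\Psi\ge\Psi/t$. On the lateral boundary of this region, $\Psi\ge t^{-\beta}\ge z$. Therefore $z\le\Psi$, and so $|u|\le C\eps+Ce^{-cA^2}$ on $B_A\times[1/5,2/5]$. Lemma \ref{lem:fw} with $r^2=1/5$ gives $|u(0,1)|\le\kappa$, a contradiction.
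\end{proof}

We also need a purely local criterion, see \cite[Theorem 2]{CDZ} and \cite[Section 3]{WW}.

\begin{lemma}\label{lem:eps}
There are $\eps_*,\delta_*>0$ such that every classical solution in $B_r\times(-r^2,r^2)$ with $\iint|u|^{p+1}\le\eps_*r^{n+2-m}$ satisfies $|u|\le Cr^{-2\beta}$ in $B_{\delta_*r}\times(-\delta_*^2r^2,\delta_*^2r^2)$.
\end{lemma}

The cited statements also assume that $\iint|\nabla u|^2$ is small. This follows on a smaller cylinder by testing the equation with $u$ times a cutoff.

\section{Carleman inequalities}\label{sec:Car}
We use the two-sphere one-cylinder inequality of Escauriaza, Fern\'andez and Vessella \cite[Theorem 2]{EFV}. If $|v_t-\Delta v|\le M|v|$ in $B_4\times[-16,0]$, then
\begin{equation}\label{eq:EFV}
 \|v(0)\|_{L^2(B_1)}\le C\|v(0)\|_{L^2(B_{1/4})}^{\alpha}\|v\|_{L^2(B_4\times(-16,0))}^{1-\alpha},
\end{equation}
where $C$ and $\alpha\in(0,1)$ depend only on $n$ and $M$.

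The next two lemmas are simple relatives of the Carleman inequalities in \cite{ESS,Ta}. Let $S=\Delta+F$ and $\cA=-2\nabla\phi\cdot\nabla-\Delta\phi$. For compactly supported $g$, integration by parts gives
\begin{equation}\label{eq:comm}
 2\int Sg\,\cA g=\int4\nabla^2\phi(\nabla g,\nabla g)+(2\nabla\phi\cdot\nabla F-\Delta^2\phi)g^2 .
\end{equation}

\begin{lemma}\label{lem:ell}
For $a>0$ and $v\in C_0^2(\R^n\setminus\{0\})$, we have $a\|e^{a|y|}v\|_2\le\|e^{a|y|}\cL v\|_2$.
\end{lemma}

\begin{proof}
Put $g=e^{a|y|}v$. Then $e^{a|y|}\cL v=Sg+\cA g$ with $\phi=a|y|+|y|^2/8$ and $F=a^2+a|y|/2+n/4$. Here $\phi$ is convex, $2\nabla\phi\cdot\nabla F\ge a^2$, and $\Delta^2\phi\le0$ since $n\ge3$. The lemma follows from \eqref{eq:comm}.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $R$ be large. Assume that $|v_t-\Delta v|\le|v|$ and $|v|+|\nabla v|\le1$ in $B_{R+1}\times[-3,0]$, and that $|v(\cdot,0)|\le e^{-R^2}$. Then $\int_{-2}^0\int_{B_1}v^2\le e^{-R^2/50}$.
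\end{lemma}

\begin{proof}
Put $s=1-t\in[1,4]$ and $\phi=(R^2-|x|^2)/(8s)$. Let $\chi\in C_0^\infty(B_{R+1})$ be a cutoff equal to $1$ on $B_R$, and set $g=e^\phi\chi v$. Then
\[
 e^\phi(\partial_s+\Delta)(\chi v)=Sg+(g_s+\cA g),\qquad F=\frac{2R^2-|x|^2}{16s^2}.
\]
Since $\phi\le0$ on the support of $\nabla\chi$, \eqref{eq:comm} gives
\[
 \frac d{ds}\big(s\langle Sg,g\rangle\big)+\frac{R^2}{8s^2}\|g\|_2^2=2s\langle Sg,g_s+\cA g\rangle\le8\|g\|_2^2+CR^n .
\]
We have $\langle Sg,g\rangle\le\int Fg^2\le1$ at $s=1$, and $-\langle Sg,g\rangle\le CR^{n+2}e^{R^2/16}$ at $s=4$. Hence $\int_1^4\|g\|_2^2\,ds\le CR^{n+2}e^{R^2/16}$. The lemma follows because $e^{2\phi}\ge e^{(R^2-1)/12}$ on $B_1\times[1,3]$.
\end{proof}

\section{Almost self-similar solutions}\label{sec:key}
In this section we prove the following lower bound.

\begin{proposition}\label{pro:key}
There are $A_0$ and $C_0$ such that the following holds for $A\ge A_0$ and $L\ge A^{C_0}$. Let $u$ have energy at most $A$ on $[-9,0]$, and put $w=w_{(0,0)}$. Assume that $|u(0,0)|\ge1$, that $\|u(t_0)\|_{q_c}\le A$ for some $t_0\in[-2,-1]$, and that
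\begin{equation}\label{eq:small}
 \int w_\tau(y,0)^2\rho\,dy+\int_{-\log9}^{\log L}\int w_\tau^2\rho\,dyd\tau\le e^{-L}.
\end{equation}
Then $\int_{1\le|x|\le L}|u(x,0)|^{q_c}dx\ge e^{-CL}$.
\end{proposition}

We assume these hypotheses throughout the section. The constants $A_0$ and $C_0$ are chosen last, and no other constant depends on them. Put
\[
 X:=L^{1/4},\qquad W:=w(\cdot,0)=u(\cdot,-1),\qquad\mu:=|W|^{p+1}dy .
\]
By \eqref{eq:w} and \eqref{eq:small},
\begin{equation}\label{eq:W}
 \cL W-\beta W+|W|^{p-1}W=g,\qquad\|g\|_{L^2(B_{3X})}\le e^{-L/4}.
\end{equation}
For an interval $J$, let $\mu_J$ be the measure with density $|J|^{-1}\int_J|w|^{p+1}d\tau$. We first show that $\mu_J$ hardly depends on $J$.

\begin{lemma}\label{lem:tr}
Let $r\ge1/(2L)$, $B_{2r}(z)\subset B_{10X}$, $J\subset[-\log9,\log L]$ and $|J|\ge L^{-2}$. Then
\[
 \mu(B_r(z))\le\mu_J(B_{2r}(z))+e^{-L/4},\qquad\mu_J(B_r(z))\le\mu(B_{2r}(z))+e^{-L/4}.
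\]
\end{lemma}

\begin{proof}
Choose $\phi$ such that $\phi\rho$ is a cutoff between the two balls. Since $X^2=\sqrt L$, the functions $\phi$, $\nabla\phi$ and $\cL\phi$ are bounded by $e^{L/16}$. Let $\cE_\phi$ be the energy with $\rho$ replaced by $\phi\rho$. Then
\begin{gather*}
 \cE_\phi'=-\int w_\tau^2\phi\rho-\int w_\tau\nabla w\cdot\nabla\phi\,\rho,\\
 \frac2m\int|w|^{p+1}\phi\rho=2\cE_\phi-\frac12\int w^2(\cL\phi)\rho+\int ww_\tau\phi\rho .
\end{gather*}
By \eqref{eq:GK2}, \eqref{eq:GK3} and \eqref{eq:small}, the first two terms on the right of the second identity oscillate by at most $e^{-L/3}$ on $[-\log9,\log L]$. The last term is at most $e^{-L/3}$ in absolute value, both at $\tau=0$ and on average over $J$.
\end{proof}

Let $t\in[-4,0]$ and $|z|\le4X$. Cut $[t-4,t-3]$ into intervals of length comparable to $1/X$, so short that on each of them the image of $B_1(z)$ in the variable $y$ stays in a fixed unit ball. Lemma \ref{lem:tr} then gives
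\begin{equation}\label{eq:cyl}
 \int_{t-4}^{t-3}\int_{B_1(z)}|u|^{p+1}\le C\sup_{|z|/3-4\le|y|\le|z|+4}\mu(B_1(y))+Ce^{-L/4}.
\end{equation}

\begin{lemma}\label{lem:ext}
There is $R_0\in[2,A^C]$ such that $|u(x,t)|\le1$ for $R_0\le|x|\le3X$ and $-4\le t\le0$.
\end{lemma}

\begin{proof}
Take $\eps$ from Lemma \ref{lem:LS} with $\kappa=1$. Among any $(A/\eps)^{q_c}+1$ disjoint annuli of width $6A^2$, there is one on which $u(t_0)$ has $L^{q_c}$ norm at most $\eps$. Hence there is $R\in[2,A^C]$ such that $|u(x,t)|\le C$ for $||x|-R|\le1$ and $-1/2\le t\le0$.

Let $8R\le|y|\le5X$, and let $J$ be the interval of length $c/R$ starting at $\tau=2\log(|y|/R)$. Then $B_2(y)\times J$ corresponds to a part of the above region. So $|w|\le C(R/|y|)^{2\beta}$ there, and Lemma \ref{lem:tr} gives
\[
 \mu(B_1(y))\le C(R/|y|)^m+e^{-L/4}.
\]
Take $R_0=C(R+A)$ with $C$ large, and apply \eqref{eq:cyl} and Lemma \ref{lem:fw} with $r=\kappa=1$.
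\end{proof}

Put $r_0:=c_1/R_0$, where $c_1=c_1(n,p)$ is small. From now on we consider only points $y\in B_{3R_0}$ and radii $r\in[1/L,r_0]$. For a small constant $\eps_1=\eps_1(n,p)$, we call $y$ \emph{$r$-light} if $\mu(B_r(y))\le\eps_1r^{n-m}$, and \emph{$r$-heavy} if $\mu(B_r(y))\ge\eps_1r^{n-m}$.

\begin{lemma}\label{lem:lh}
There are $\delta,\alpha\in(0,1)$, depending only on $n$ and $p$, such that the following hold.

{\rm(i)} If $y$ is $r$-light, then $|W|+r|\nabla W|\le Cr^{-2\beta}$ in $B_{\delta r}(y)$, and
\begin{equation}\label{eq:step}
 \|W\|_{C^1(B_{\delta r}(y))}\le r^{-C}\|W\|_{L^2(B_{\delta r/2}(y))}^\alpha .
\end{equation}

{\rm(ii)} A set of $r$-heavy points with mutual distances at least $2r$ has at most $A^C$ elements.
\end{lemma}

\begin{proof}
(i) Since $|y|r^2\le3c_1r$, the cylinder $B_{r/4}(y)\times\{|t+1|<r^2/16\}$ is mapped into $B_{r/2}(y)\times[-r^2,r^2]$ by the similarity variables. By Lemmas \ref{lem:tr} and \ref{lem:eps}, $|u|\le Cr^{-2\beta}$ on $B_{8\delta r}(y)\times[-1-64\delta^2r^2,-1]$ for some $\delta>0$. Interior estimates bound $W$ in $C^{1,1/2}(B_{2\delta r}(y))$. The rescaled inequality \eqref{eq:EFV} and interpolation give \eqref{eq:step}.

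(ii) Let $y$ be $r$-heavy. Apply Lemma \ref{lem:tr} with $J=-\log(-t_0)+[r^2,2r^2]$. We find a point of $B_{2r}(y)\times J$ where $|w|\ge cr^{-2\beta}$. In the original variables, this is a point $(x,t)$ with
\[
 |x-\sqrt{-t_0}\,y|\le Cr,\qquad t-t_0\le Cr^2,\qquad|u(x,t)|>\kappa(t-t_0)^{-\beta},
\]
where $\kappa=\kappa(n,p)$. By Lemma \ref{lem:LS}, the integral of $|u(t_0)|^{q_c}$ over $B_{CA^2r}(\sqrt{-t_0}\,y)$ is at least $c$. For the given set of points, these balls overlap at most $CA^{2n}$ times. Since $\|u(t_0)\|_{q_c}\le A$, (ii) follows.
\end{proof}

The next lemma is the place where supercriticality is essential.

\begin{lemma}\label{lem:poh}
Let $z\in B_{3R_0}$, $\lambda\le r_0$ and $e^{-L/4}\le\eta\le1$. If $|W|+|\nabla W|\le\eta$ in $B_{2\lambda}(z)\setminus B_\lambda(z)$, then $\mu(B_\lambda(z))\le\lambda^{-C}\eta^2$.
\end{lemma}

\begin{proof}
Let $v=\psi W$, where $\psi$ is a cutoff between the two balls. By \eqref{eq:W},
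\[
 \Delta v+|v|^{p-1}v=h:=\tfrac12y\cdot\nabla v+\beta v+f,\qquad\|f\|_2\le C\lambda^{-2}\eta .
\]
Multiply this by $(y-z)\cdot\nabla v+nv/(p+1)$. The Pohozaev identity and the Poincar\'e inequality give
\[
 \Big(\frac{n-2}2-\frac n{p+1}\Big)\|\nabla v\|_2^2\le C\lambda\|h\|_2\|\nabla v\|_2,\qquad\|h\|_2\le CR_0\|\nabla v\|_2+\|f\|_2 .
\]
The coefficient on the left is positive, and $\lambda R_0\le c_1$. For small $c_1$, we obtain $\|\nabla v\|_2\le C\|f\|_2$. Finally, $\int|v|^{p+1}=\|\nabla v\|_2^2+\int hv\le C\|f\|_2^2$.
\end{proof}

We call $y$ \emph{$(r,\Lambda)$-exposed} if
\[
 \mu(B_r(y))=\eps_1r^{n-m}\quad\mbox{and}\quad\|W\|_{C^1(B_{\delta r}(y))}\le e^{-\Lambda}.
\]
Such a point is both $r$-light and $r$-heavy. Put $\theta:=\delta/30$.

\begin{lemma}\label{lem:br}
There are $\gamma\in(0,1)$ and $C_1$ such that the following holds. Let $y\in B_{2R_0}$ be $(r,\Lambda)$-exposed, where $\theta r\ge1/L$ and $C_1\log(1/r)\le\Lambda\le L/4$. Then $B_{3r}(y)$ contains two $(\theta r,\gamma\Lambda)$-exposed points at distance greater than $10\theta r$.
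\end{lemma}

\begin{proof}
Put $r'=\theta r$. Let $\Omega$ be the connected component of the open set
\[
 \{z\in B_{3r}(y);\ \mu(B_{r'}(z))<\eps_1r'^{\,n-m}\}
\]
that contains $y$. Since $W$ is small in $B_{\delta r}(y)$, we have $B_{\delta r/2}(y)\subset\Omega$.

The set $\overline\Omega$ is connected, has diameter at most $6r'/\theta$, and consists of $r'$-light points. Using a maximal $(\delta r'/8)$-separated subset, we can join $y$ to any $z\in\overline\Omega$ by a chain of at most $C$ points of $\overline\Omega$, with steps of length at most $\delta r'/2$. Applying \eqref{eq:step} along the chain, we get
\begin{equation}\label{eq:Om}
 \|W\|_{C^1(B_{\delta r'}(z))}\le e^{-\gamma\Lambda}\quad\mbox{for all }z\in\overline\Omega,
\end{equation}
if $\gamma$ is small and $C_1$ is large. In particular, every point of $\Gamma:=\partial\Omega\cap B_{3r}(y)$ is $(r',\gamma\Lambda)$-exposed.

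There is a point $z\in\Gamma\cap B_r(y)$. Otherwise $B_r(y)\subset\Omega$, and \eqref{eq:Om} contradicts $\mu(B_r(y))=\eps_1r^{n-m}$. Note that $|z-y|\ge\delta r/2=15r'$.

Suppose that $\Gamma\subset\overline{B_{10r'}(z)}$. The set $B_{3r}(y)\setminus\overline{B_{10r'}(z)}$ is connected, contains $y$ and does not meet $\partial\Omega$. So it lies in $\Omega$. By \eqref{eq:Om} and Lemma \ref{lem:poh} with $\lambda=11r'$, we obtain $\mu(B_{r'}(z))\le r'^{-C}e^{-2\gamma\Lambda}$. For large $C_1$, this is impossible because $z$ is $r'$-heavy. Hence $\Gamma$ contains a point at distance greater than $10r'$ from $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:key}]
By Lemma \ref{lem:ext}, $|u|+|\nabla u|\le C$ for $X\le|x|\le3X-1$ and $-3\le t\le0$. It therefore suffices to find $x$ with $||x|-2X|\le3X/4$ and $|u(x,0)|>e^{-L}$. Suppose that there is none. Apply Lemma \ref{lem:gauss} with $R=X/2$ to translates of $u/C$. Together with interior estimates, this gives
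\begin{equation}\label{eq:far}
 |W|+|\nabla W|\le e^{-cX^2}\quad\mbox{for }2X\le|y|\le2X+1 .
\end{equation}

Let $R_*$ be the largest value of $|y|$ among the $r_0$-heavy points of $\overline{B_{2R_0}}$, and put $R_*=0$ if there are none. Lemma \ref{lem:ext} gives $R_*\le R_0+1$. By continuity, all points with $R_*\le|y|\le2R_0$ are $r_0$-light. Lemmas \ref{lem:ext} and \ref{lem:lh} then show that
\[
 |W|+|\nabla W|\le A^C\quad\mbox{for }R_*\le|y|\le2X+1 .
\]

Put $d=\delta r_0/4$ and $a=L^{1/8}$. Let $\chi$ be a radial cutoff which is supported in $\{R_*+d\le|y|\le2X+1\}$ and equals $1$ for $R_*+2d\le|y|\le2X$. We apply Lemma \ref{lem:ell} to $\chi W$. The potential $\beta-|W|^{p-1}$ is absorbed, since it is bounded by $A^C\le a/2$. By \eqref{eq:W} and \eqref{eq:far},
\[
 \|e^{a|y|}\chi W\|_2\le A^Ce^{a(R_*+2d)}+e^{a(2X+1)}\big(CX^Ce^{-cX^2}+e^{-L/4}\big).
\]
The last term is at most $1$, because $aX=L^{3/8}$ and $X^2=L^{1/2}$. Thus
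\[
 \|W\|_{L^2(R_*+3d\le|y|\le2X)}\le A^Ce^{-ad}.
\]
Starting from radius $R_*+5d$ and moving inward along rays, four applications of \eqref{eq:step} give
\begin{equation}\label{eq:start}
 \|W\|_{C^1(B_{\delta r_0}(y))}\le e^{-\Lambda_0}\quad\mbox{for }|y|=R_*,\qquad\Lambda_0:=L^{1/10}.
\end{equation}

If there is no $r_0$-heavy point in $\overline{B_{2R_0}}$, these estimates give $\mu(B_{2X})\le e^{-\Lambda_0}$. Then \eqref{eq:cyl} and Lemma \ref{lem:fw} yield $|u(0,0)|\le1/2$, contrary to the hypothesis.

Hence there is an $r_0$-heavy point with $|y|=R_*$. It is also $r_0$-light, so it is $(r_0,\Lambda_0)$-exposed by \eqref{eq:start}. We apply Lemma \ref{lem:br} repeatedly. In the $j$th generation we obtain $2^j$ points which are $(r_j,\gamma^j\Lambda_0)$-exposed, where $r_j=\theta^jr_0$. All descendants of such a point lie within $4r_j$ of it. So the points stay in $B_{2R_0}$, and those of the $j$th generation have mutual distances at least $2r_j$.

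Take $j\le C\log A$ such that $2^j$ exceeds the bound in Lemma \ref{lem:lh} (ii). Up to this generation, the radii are at least $A^{-C}$ and the exponents are at least $A^{-C}L^{1/10}$. Hence the hypotheses of Lemma \ref{lem:br} hold at every step if $C_0$ is large. This contradicts Lemma \ref{lem:lh} (ii).
\end{proof}

\section{Self-similar solutions with small tails}\label{sec:ex}

\begin{proposition}\label{pro:profile}
Let $n=2k\ge4$ and $p_S<p<(n+6)/(n-2)$. For every large even integer $\ell$, there is a classical solution $W$ of $\cL W-\beta W+|W|^{p-1}W=0$ in $\R^n$ such that
\[ c\le\|W\|_\infty\le\ell^C,\qquad|W(y)|\le e^{-c\ell}|y|^{-2\beta}\ \mbox{ for }|y|\ge C .
\]
\end{proposition}

The proof uses the penalization of del Pino and Felmer \cite{dPF}. We treat the position of the unpenalized region as an additional variable, in the spirit of the scaling variable of Jeanjean \cite{Je}. Below, $o(1)$ refers to $\ell\to\infty$.

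\begin{proof}
\emph{Step 1: the setting.} Write $y=\sqrt{2(n-m)}\,e^s\omega$ with $\omega\in S^{n-1}$, and $W=|y|^{-2\beta}V(s,\omega)$. The equation becomes
\begin{equation}\label{eq:V}
 V_{ss}+\Phi'V_s+\Delta_\omega V-\nu V+|V|^{p-1}V=0\quad\mbox{on }\R\times S^{n-1},
\end{equation}
where $\nu:=2\beta(n-2-2\beta)>0$ and $\Phi(s):=(n-m)(s-(e^{2s}-1)/2)$. The function $\Phi$ is strictly concave, with maximum $\Phi(0)=0$.

Identify $\R^n$ with $\mathbf C^k$. We call $V$ symmetric if it is invariant under the real orthogonal group $O(k)$ and $V(s,e^{i\pi/\ell}\omega)=-V(s,\omega)$. An example is $\varphi(s)\operatorname{Re}(\sum\omega_j^2)^{\ell/2}$. Wirtinger's inequality on the circles $\vartheta\mapsto e^{i\vartheta}\omega$ gives
\begin{equation}\label{eq:wirt}
 \int_{S^{n-1}}|\nabla_\omega V|^2\ge\ell^2\int_{S^{n-1}}V^2 .
\end{equation}
All orbits of $O(k)$ have dimension at least $k-1$. By Hebey and Vaugon \cite{HV}, on bounded cylinders the invariant $H^1$ functions embed into $L^r$ for $r\le2(k+1)/(k-1)$, compactly if the inequality is strict. Our assumption on $p$ says that $p+1<2(k+1)/(k-1)$.

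Put $\mathsf q(V):=V_s^2+|\nabla_\omega V|^2+\nu V^2$. Let $S$ be the infimum of $\int\mathsf q(V)/\|V\|_{p+1}^2$ over symmetric $V$, without weight. The embedding and the example give $c\le S\le C\ell^2$. Put $e_0:=S^{m/2}$. Let $H$ be the space of symmetric $V$ with $\|V\|^2:=\int\mathsf q(V)e^\Phi<\infty$.

Fix a small $\delta_1>0$, and then $\delta>0$ much smaller than $\delta_1^2$. By \eqref{eq:wirt}, cutoffs in $s$ at scale $\delta$ produce relative errors $o(1)$. Hence, for $|\sigma|\le2\delta_1$,
\begin{equation}\label{eq:sob}
 S\|V\|_{L^{p+1}(|s-\sigma|\le2\delta)}^2\le\big(e^{-\Phi(\sigma)}+O(\delta)+o(1)\big)\|V\|^2 .
\end{equation}
If $\sum\eta_i(s)^2=1$, then $\|V\|_{p+1}^2\le\sum\|\eta_iV\|_{p+1}^2$. Localizing an almost minimizer and translating it, we find a symmetric $V_0$, supported in $|s|\le\delta$, whose quotient is $(1+o(1))S$.

\emph{Step 2: linking.} Put $f_0(v):=\min\{|v|^{p-1},\nu\}v$ and $F_0(v):=\int_0^vf_0$. Set $P(v):=|v|^{p+1}/(p+1)-F_0(v)$. Then $P\ge0$, and $P(v)=0$ exactly when $|v|^{p-1}\le\nu$. Let $\chi$ be a smooth even cutoff with $\chi=1$ on $[-\delta,\delta]$, $\chi=0$ outside $(-2\delta,2\delta)$, and $\chi'<0$ on $(\delta,2\delta)$. Let $\zeta$ be a smooth odd nondecreasing function with $\zeta(\sigma)=\sigma$ on $[0,\delta_1]$, $\zeta'=0$ on $[2\delta_1,\infty)$ and $|\zeta|\le2\delta_1$. On $H\times\R$, define the $C^1$ functional
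\[
 J(V,\sigma):=\frac{\|V\|^2}2-\int\big(F_0(V)+\chi(s-\zeta(\sigma))P(V)\big)e^\Phi-e_0(|\sigma|-\delta_1)_+^2 .
\]

Consider $h_0(t,\sigma):=(tV_0(\cdot-\sigma),\sigma)$ on $D:=[0,t_1]\times[-\delta_1,\delta_1]$, with $t_1$ large. Then
\[
 \max_tJ(h_0(t,\sigma))=\big(e^{\Phi(\sigma)}+O(\delta)+o(1)\big)e_0/m .
\]
On $\Sigma:=\{\|V\|^2=e_0,\ \sigma=0\}$, \eqref{eq:wirt} and \eqref{eq:sob} give $J\ge(1-O(\delta)-o(1))e_0/m$. Since $\Phi(\pm\delta_1)\le-c\delta_1^2$, we get $\max_{\partial D}J\circ h_0<\inf_\Sigma J$. By the Poincar\'e--Miranda theorem, every continuous map on $D$ that agrees with $h_0$ on $\partial D$ meets $\Sigma$. The minimax principle \cite[Theorem 2.8]{Wi} gives a Palais--Smale sequence $(V_j,\sigma_j)$ at a level $(1+O(\delta)+o(1))e_0/m$.

We have $|\sigma_j|\le2\delta_1$ for large $j$, since $|\partial_\sigma J|\ge2e_0\delta_1$ elsewhere. Moreover, for $|\sigma|\le2\delta_1$,
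\[
 J-\frac{\langle\partial_VJ,V\rangle}{p+1}\ge\Big(\frac1m-o(1)\Big)\|V\|^2-e_0\delta_1^2 ,
\]
so $V_j$ is bounded. The first two terms $\|V\|^2/2-\int F_0(V)e^\Phi$ are uniformly convex by \eqref{eq:wirt}, and the term with $\chi P$ has a compact gradient. Hence a subsequence converges to a critical point $(V,\sigma)$ with $e_0/m\le\|V\|^2\le(1+O(\delta_1^2))e_0$.

Put $\bar\sigma=\zeta(\sigma)$, and from now on write $\chi$ for $\chi(s-\bar\sigma)$. Averaging test functions over the symmetry group, we see that
\begin{equation}\label{eq:pen}
 V_{ss}+\Phi'V_s+\Delta_\omega V-\nu V+f_0(V)+\chi P'(V)=0 .
\end{equation}
Moser iteration with the subcritical embedding above gives $|V|\le\ell^C$ for $|s|\le2$.

\emph{Step 3: decay.} Testing \eqref{eq:pen} with $V$ gives $\int\chi|V|^{p+1}\le3e_0/2$. So the integral of $\chi|V|^{p+1}$ is at most $3e_0/4$ on one of the two sides $\pm(s-\bar\sigma)>0$. Let $d(s)$ be either $(\pm(s-\bar\sigma))_+$ for that side, or $(|s-\bar\sigma|-2\delta)_+$. Let $\eta(s)$ be a bounded Lipschitz function that vanishes where $d=0$. Test \eqref{eq:pen} with $\eta^2V$. By the H\"older inequality, \eqref{eq:wirt} and \eqref{eq:sob},
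\[
 \|\eta V\|^2\le\int\eta'^2V^2e^\Phi+\big((3/4)^{2/m}+O(\delta_1^2)+o(1)\big)\|\eta V\|^2 .
\]
The last term can be absorbed. Take $\eta=\min\{e^{c\ell d}-1,N\}$ with $c$ small, use \eqref{eq:wirt}, and let $N\to\infty$. We obtain
\begin{equation}\label{eq:agmon}
 \int e^{2c\ell d}V^2e^\Phi\le\ell^C .
\end{equation}
By elliptic estimates, $|V|+|\nabla V|\le e^{-c\ell}$ where $|s|\le1$ and $d\ge\delta/2$. In particular, $P(V)=0$ on at least one of the two transition zones $\delta\le\pm(s-\bar\sigma)\le2\delta$. So $\chi'P(V)$ does not change sign.

\emph{Step 4: the penalization is inactive.} The condition $\partial_\sigma J=0$ reads
\begin{equation}\label{eq:force}
 \zeta'(\sigma)\int\chi'P(V)e^\Phi=2e_0(|\sigma|-\delta_1)_+\operatorname{sgn}\sigma .
\end{equation}
Suppose that $\sigma>\delta_1$. Then $\int\chi'P(V)>0$. Multiplying \eqref{eq:pen} by $V_s$ and integrating over $|s|\le1$ without weight, we get
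\[
 \int_{|s|\le1}\Phi'V_s^2=\int\chi'P(V)+O(e^{-c\ell})\ge-Ce^{-c\ell}.
\]
Now $V_s$ is exponentially small for $-1\le s\le\delta_1/2$, and $\Phi'\le-c$ for $s\ge\delta_1/2$. Hence $\int_{|s|\le1}V_s^2\le Ce^{-c\ell}$. Since $V$ is exponentially small at $s=1$, also $\int_{|s|\le1}V^2\le Ce^{-c\ell}$. This contradicts
\[
 e_0/m\le\|V\|^2\le C\int\chi|V|^{p+1}\le\ell^C\int_{|s|\le1}V^2 .
\]
The case $\sigma<-\delta_1$ is excluded in the same way. Thus $|\sigma|\le\delta_1$, and \eqref{eq:force} shows that $|V|^{p-1}\le\nu$ on both transition zones.

Consider a half-cylinder on which $\chi=0$ and on whose boundary $|V|\le b$. Test \eqref{eq:pen} there with $\operatorname{sgn}(V)(|V|-b)_+$. Since $|f_0(V)|\le\nu|V|$, this gives $|V|\le b$ on the half-cylinder. Consequently, $|V|^{p-1}\le\nu$ wherever $\chi<1$, so $V$ solves \eqref{eq:V}. Likewise, $|V|\le e^{-c\ell}$ for $|s|\ge1$.

By \eqref{eq:agmon} and elliptic estimates, $|V|\le\ell^Ce^{-c\ell|s|}$ for $s\le-1$. Hence $|W|\le\ell^C$, and the singularity at the origin is removable. Finally, $V\ne0$ forces $|V|^{p-1}>\nu$ at some point with $|s|\le1$. So $\|W\|_\infty\ge c$.
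\end{proof}

\section{Proof of main theorems}\label{sec:pr}
We first add up the traces left by different scales.

\begin{proposition}\label{pro:sum}
Let $A\ge A_0$ and $t_1<\dots<t_N<t_*$, with $t_*-t_{j+1}\le(t_*-t_j)/2$. Let $u$ have energy at most $A$ on $[t_1,t_*]$. Assume that $\|u(t)\|_{q_c}\le A$ for $t=t_1,\dots,t_N,t_*$, and that $|u(x_*,t_*)|\ge(t_*-t_N)^{-\beta}$ for some $x_*$. Then $N\le\exp(A^C)$.
\end{proposition}

\begin{proof}
Put $L=A^{C_0}$, $w=w_{(x_*,t_*)}$ and $\tau_j=-\log(t_*-t_j)$. For $5\le j\le N-1$, the intervals $[\tau_j-\log9,\tau_j+\log(2L)]$ lie in $[\tau_1,\infty)$ and overlap at most $C\log L$ times. By \eqref{eq:GK1} and \eqref{eq:GK2}, $\int_{\tau_1}^\infty\int w_\tau^2\rho\le A$. So, apart from at most $CAe^L\log L$ indices, the integral of $\int w_\tau^2\rho$ over the $j$th interval is at most $e^{-L}/4$.

For each remaining index, choose $\tau_j'\in[\tau_j,\tau_j+\log2]$ at which $\int w_\tau^2\rho\le e^{-L}/2$, and put $\lambda_j=e^{-\tau_j'/2}$. The function $\lambda_j^{2\beta}u(x_*+\lambda_jx,t_*+\lambda_j^2t)$ satisfies the hypotheses of Proposition \ref{pro:key}. Therefore
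\[
 \int_{\lambda_j\le|x-x_*|\le L\lambda_j}|u(x,t_*)|^{q_c}dx\ge e^{-CL}.
\]
These annuli overlap at most $C\log L$ times. Hence there are at most $CA^{q_c}e^{CL}\log L$ remaining indices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:count}]
The functions $u$ and $\nabla u$ are bounded at time $T/2$. By the monotonicity, there is $A_0(u)$ such that $u$ has energy at most $A_0(u)$ on $[T/2,t_*]$ for every $t_*<T$.

Take $K$ indices of the same parity from the set to be counted. Choose times $t_1<\dots<t_K$ in the corresponding intervals with $\|u(t_i)\|_{q_c}<A$. Then $T-t_{i+1}\le(T-t_i)/2$. Put $t_*=t_K$, so that also $t_*-t_{i+1}\le(t_*-t_i)/2$. Comparison with the ordinary differential equation gives $\|u(t_*)\|_\infty\ge c(T-t_*)^{-\beta}$. So Proposition \ref{pro:sum} applies with $N=K-K_0$, where $K_0=K_0(p)$. This proves the first assertion. The second follows by taking $A=(\frac12\log J)^{1/C}$ and $c<1/C$.
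\end{proof}

\begin{proof}[Proof of Theorem \ref{th:apriori}]
We may assume that $A$ is large. By the H\"older inequality, $\int|w|^{p+1}\rho\le CA^{p+1}$ for every center $(a,b)$ with $b\le t$. The first inequality in \eqref{eq:GK3} and the monotonicity show that $u$ has energy at most $A':=CA^{p+1}$ on $[t/2,t]$.

Choose $x_*$ with $|u(x_*,t)|\ge\|u(t)\|_\infty/2$. If $(2^{-N}t)^\beta|u(x_*,t)|\ge1$, then Proposition \ref{pro:sum} with $t_*=t$ and $t_j=t-2^{-j}t$ gives $N\le\exp(A^C)$. This is the first estimate.

Now let $u\ge0$. Consider the dyadic radii $r$ with $8r^2\le t$ and $u(x_*,t)>r^{-2\beta}$. For each of them, Lemma \ref{lem:fw} gives a point $z_r$ and a time $s\in[t-4r^2,t-3r^2]$ with $\int_{B_r(z_r)}u(s)^{p+1}\ge cr^{n-m}$. Interpolation between $L^1$ and $L^{q_c}$ yields $\int_{B_r(z_r)}u(s)\ge A^{-C}r^{n-2\beta}$. Hence
\[
 u(t)\ge e^{(t-s)\Delta}u(s)\ge A^{-C}r^{-2\beta}\quad\mbox{on }B_r(z_r).
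\]
Since $2\beta q_c=n$, summing a geometric series gives $\sum_rr^{-n}1_{B_r(z_r)}\le A^Cu(t)^{q_c}$. Integrating in $x$, we see that there are at most $A^C$ such radii. This is the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Let $W$ be given by Proposition \ref{pro:profile}, and denote by $c_2$ the constant in the exponent of its tail. The function $U:=(1-t)^{-\beta}W(x/\sqrt{1-t})$ solves the equation for $t<1$. For $|x|\ge C$ and $0\le t<1$, we have $|U|+|\nabla U|\le C|x|^{-2\beta}$ by interior estimates. Put
\[
 \Lambda=e^{c_2\ell/2},\qquad t_*=1-e^{-\Lambda},\qquad R=\exp(\ell^{C_2}\Lambda),
\]
where $C_2$ is large. Let $\psi$ be a cutoff between $B_R$ and $B_{2R}$. For $0\le t\le t_*$,
\[
 \|\psi U(t)\|_{q_c}^{q_c}\le\ell^C+Ce^{-c_2q_c\ell}(\log R+\Lambda)\le2\ell^C .
\]
Moreover, $\psi U$ solves the equation up to an error of size $C/R$ in $L^{q_c}\cap L^\infty$.

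Let $u$ be the solution with $u_0=\psi W$, and set $z=u-\psi U$. As long as $|z|\le1$, the difference of the nonlinear terms is at most $\ell^C(1-t)^{-1}|z|$. The Gronwall inequality shows that $u$ exists beyond $t_*$ and that
\[
 \|z(t)\|_{q_c}+\|z(t)\|_\infty\le CR^{-1}\exp(\ell^C\Lambda)\le1/2\quad\mbox{for }0\le t\le t_* .
\]
Thus $\sup_{t\le t_*}\|u(t)\|_{q_c}\le\ell^{C_3}$ for some $C_3$, while $\|u(t_*)\|_\infty\ge c\exp(\beta e^{c_2\ell/2})$. Taking the largest even $\ell$ with $\ell^{C_3}\le A$ completes the proof.
\end{proof}

\end{document}
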